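\documentclass[a4paper]{article}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ec}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\sca}[1]{\langle #1\rangle}

\title{A double logarithmic bound on the roughness of periodic elastic media\\ at the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

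\begin{document}
\maketitle

\begin{abstract}
We study a harmonic field on a four-dimensional lattice, placed in a periodic potential with independent uniform phases. This setting includes the random-phase sine-Gordon model and the random field XY model without vortices. Chitra, Giamarchi and Le Doussal predicted that the mean square displacement at distance $r$ grows like $\log\log r$, while the linearized theory gives $\log r$. We prove the upper bound in this prediction, at every temperature and for ground states. The disorder may be arbitrarily strong, and the constant in front of $\log\log r$ does not depend on it. The result follows from a bound on the power spectrum of the pinning force, which we show to decay, on average over scales, at least at the predicted inverse logarithmic rate.
\end{abstract}

\section{Introduction}

Charge density waves and vortex lattices are periodic structures that deform elastically under the effect of impurities. The size of these deformations at large distances has been studied for a long time in physics \cite{Lar,Nat,Kor,GLD}, and more recently in mathematics \cite{DHP,DEHP,GS}. Larkin \cite{Lar} replaced the impurities by independent random forces. He obtained a mean square displacement at distance $r$ of order $r^{4-d}$ in dimension $d<4$, and the same computation gives $\log r$ when $d=4$. It was later understood that periodicity should make the true growth much slower. This is the starting point of the theory of the \emph{Bragg glass} \cite{GLD}.

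The standard model has a single component. Let $m\in(0,1]$, let $L\geq 1/m$ be an integer, and set $\T=(\Z/L\Z)^4$ and $A=-\Delta+m^2$, where $\Delta u(x)=\sum_{|e|=1}(u(x+e)-u(x))$. The mass $m$ serves as an infrared cutoff. The disorder consists of two independent ingredients:
\begin{itemize}
\item[-] a random family $W=(W_x,x\in\T)$ of continuous $1$-periodic functions from $\R$ to $\R$, whose law is invariant under the translations of $\T$;
\item[-] a family $\theta=(\theta_x,x\in\T)$ of independent \emph{phases}, uniformly distributed on $\R/\Z$.
\end{itemize}
We write $\E$ for the expectation over $(W,\theta)$. The energy of a configuration $\phi\in\R^\T$ is
\begin{equation}\label{eq:H}
H(\phi)=\frac12\sca{\phi,A\phi}+\sum_{x\in\T}W_x(\phi_x+\theta_x).
\end{equation}
For $\beta\in(0,\infty)$, let $\mu_\beta$ be the probability measure proportional to $\rme^{-\beta H(\phi)}\dd\phi$. Let $\mu_\infty$ be the Dirac mass at the minimizer of $H$, which we shall see is a.s.\ unique.

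The choice $W_x(t)=z\cos(2\pi t)$ gives the \emph{random-phase sine-Gordon model}. With i.i.d.\ random amplitudes $z_x$, one obtains the XY model in an isotropic random field, with vortices excluded. More generally, any i.i.d.\ family of continuous stationary $1$-periodic potentials is of the form \eqref{eq:H}, as adding a uniform phase leaves its law unchanged.

We denote by $h=\mu_\beta(\phi)$ the mean configuration and by $f=Ah$ the \emph{pinning force}. Its power spectrum is
\[
S(k)=\sum_{x\in\T}\E(f_0f_x)\,\rme^{-\mathrm{i}k\cdot x}\geq0,\qquad k\in\tfrac{2\pi}{L}\Z^4\cap(-\pi,\pi]^4.
\]
We measure the strength of the disorder at scale $2^j$ by
\begin{equation}\label{eq:g}
g_j=\frac{16^j}{L^4}\sum_{|k|\leq2\pi2^{-j}}S(k),\qquad 0\leq j\leq J:=\lfloor\log_2(1/m)\rfloor,
\end{equation}
which is comparable to the average of $S$ over the ball of radius $2\pi2^{-j}$. In Larkin's approximation $S$ is constant. Using the functional renormalization group of Fisher \cite{Fis}, Chitra, Giamarchi and Le Doussal \cite{CGL} predicted instead that, for weak disorder and as $m\to0$,
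\begin{equation}\label{eq:prediction}
S(k)\asymp\frac1{\log(1/|k|)}\quad(k\to0),\qquad \E\mu_\beta\big((\phi_x-\phi_0)^2\big)\sim\frac1{18}\log\log|x|\quad(|x|\to\infty).
\end{equation}

The rigorous results that we know of are far from \eqref{eq:prediction}. For the ground state in a four-dimensional box of side $L$ with zero boundary values, Dembin, Elboim, Hadas and Peled \cite{DEHP} bound the expected absolute height by $C\sqrt\lambda\log L$, where $\lambda$ is the strength of the disorder. Their theorem covers periodic potentials, and any number of components. Surfaces subject to independent random forces are studied by Dario, Harel and Peled \cite{DHP}, who find Larkin's orders of magnitude. For the planar random-phase sine-Gordon model we refer to \cite{CO,GS}.

Our aim is to prove the upper bounds in \eqref{eq:prediction}, up to a multiplicative constant and, for $S$, on average over scales. Typical height differences are then at most of order $\sqrt{\log\log|x|}$. In particular Larkin's law fails in dimension four, whatever the strength of the disorder.

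\begin{theorem}\label{thm:main}
There exists an absolute constant $C$ such that the following holds for all $m\in(0,1]$, $L\geq1/m$, $\beta\in(0,\infty]$ and every law of $W$ as above.
\begin{enumerate}[label=(\roman*)]
\item For all $x\in\Z^4$,
\[
\E\mu_\beta\big((\phi_x-\phi_0)^2\big)\leq C\big(\beta^{-1}+\log\log(|x|+3)\big),\qquad
\E\mu_\beta(\phi_0^2)\leq C\big(\beta^{-1}+\log\log(3/m)\big).
\]
\item For all integers $0\leq n\leq J$, we have $\sum_{j=n}^{2n\wedge J}g_j\leq C$.
\end{enumerate}
\end{theorem}

\begin{remark}
The first bound in (i) is uniform in $L$ and $m$, so it passes to any infinite-volume massless limit of the gradient field. We do not prove a lower bound, nor do we identify the amplitude in \eqref{eq:prediction}.
\end{remark}

The proof rests on the Fourier expansion of the free energy as a function of the phases. The frequencies in this expansion are integer-valued functions on $\T$, which we call \emph{charge configurations}. Because charges are integers, a net charge that is present at scale $2^j$ is also present at all smaller scales. Therefore, if disorder persists over many scales, a slowly varying shift of the phases produces a large response of the field. But this response is limited by monotonicity. Comparing the two estimates gives an inequality of the form $V\leq\frac12V+C\sqrt V+C$, where $V$ is the largest of the sums in (ii).

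In Section~\ref{sec:spectral} we define the spectral measure on charge configurations. The response to a shift of the phases is bounded in Section~\ref{sec:response}. In Section~\ref{sec:charges} we count charges in random cubes and prove Theorem~\ref{thm:main}. Section~\ref{sec:open} collects some open questions, and a deterministic Fourier estimate is proved in the appendix.

\section{The spectral measure of the pinning force}\label{sec:spectral}

We assume that $\beta<\infty$ until the last step of the proof. The letters $c,C,C_1,C_2$ denote positive absolute constants, and $c,C$ may change from line to line. Functions on $\T$ are identified with $L$-periodic functions on $\Z^4$, and $\hat u(k)=\sum_xu_x\rme^{-\mathrm{i}k\cdot x}$.

Let $G=A^{-1}$. This kernel is the periodization of the massive Green function of $\Z^4$, which is non-negative and at most $C(1+|x|)^{-2}\rme^{-cm|x|}$. As $mL\geq1$, we get $0\leq G(x,y)\leq C(1+\mathrm{dist}_\T(x,y))^{-2}$. Hence, for all $b\in\R^\T$ and $r\geq1$,
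\begin{equation}\label{eq:green}
\|Gb\|_\infty\leq C\big(r^2\|b\|_\infty+r^{-2}\|b\|_1\big).
\end{equation}

For fixed $W$, we regard $h$, $f$ and the free energy $F=-\beta^{-1}\log\int\rme^{-\beta H(\phi)}\dd\phi$ as $\Z^\T$-periodic functions of $\theta\in\R^\T$. The law of the disorder is invariant under $\theta\mapsto\theta+s$ for every $s\in\R^\T$. This is the \emph{statistical tilt symmetry} of \cite{SVBO}, which is also the basis of \cite{DEHP}. We combine it with the following form of the FKG inequality.

\begin{thm}[FKG inequality, see \cite{KR}]\label{thm:fkg}
Let $p$ be a positive probability density on $\R^n$ such that $p(x\vee y)p(x\wedge y)\geq p(x)p(y)$ for all $x,y$. Under $p$, any two square integrable and coordinatewise non-decreasing functions have non-negative covariance.
\end{thm}

The facts in the next lemma are classical. The third one is a static version of the no-passing rule of Middleton \cite{Mid}.

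\begin{lemma}\label{lem:basic}
Let $\Sigma$ be the covariance matrix of $\phi$ under $\mu_\beta$.
\begin{enumerate}[label=(\roman*)]
\item The function $F$ is smooth, $f=-\nabla F$, $\E h=0$, and $|f_x|\leq9$ for all $x$.
\item We have $\E\Sigma=\beta^{-1}G$.
\item If $a\in\R^\T$ is non-negative and $s=Ga$, then $\lambda\mapsto h_x(\theta+\lambda s)+\lambda s_x$ is non-decreasing for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $\psi=\phi+\theta$, the energy is $\frac12\sca{\psi-\theta,A(\psi-\theta)}+\sum_xW_x(\psi_x)$. Differentiation under the integral shows that $F$ is smooth, that $\nabla F=-Ah$, and that the Jacobian matrix of $h$ is
\begin{equation}\label{eq:jac}
\nabla h=\beta\Sigma A-\mathrm{Id}.
\end{equation}
Derivatives of periodic functions have zero average, which gives $\E h=0$ and (ii). Next, $\partial f_x/\partial\theta_x=\beta(A\Sigma A)_{xx}-A_{xx}\geq-9$. As a function of $\theta_x$, the force $f_x$ is $1$-periodic with zero mean, so $|f_x|\leq9$.

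Finally, the off-diagonal entries of $A$ are non-positive, so Theorem~\ref{thm:fkg} applies to $\mu_\beta$ and the entries of $\Sigma$ are non-negative. By \eqref{eq:jac}, the derivative in (iii) is $\beta(\Sigma a)_x\geq0$.
\end{proof}

We now write $F(\theta)=\sum_{q\in\Z^\T}F_q\,\rme^{2\pi\mathrm{i}\sca{q,\theta}}$ and define the \emph{spectral measure} on $\Z^\T\setminus\{0\}$ by
\[
\nu(\{q\})=4\pi^2\,\E|F_q|^2.
\]
It is invariant under the translations of $\T$. By Parseval's identity, for every non-negative quadratic form $\mathcal Q$ on $\R^\T$ and every $s\in\R^\T$,
\begin{equation}\label{eq:parseval}
\E\,\mathcal Q(f)=\int\mathcal Q(q)\,\nu(\dd q),\qquad
\E\,\mathcal Q\big(f(\theta+s)-f(\theta)\big)=4\int\mathcal Q(q)\sin^2\big(\pi\sca{q,s}\big)\,\nu(\dd q).
\end{equation}
These quantities are finite by Lemma~\ref{lem:basic}, which also gives $g_0=\E f_0^2\leq81$ and $g_j\leq16^jg_0$. If $g_0=0$ then all the $g_j$ vanish, so we assume that $g_0>0$.

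It is convenient to regularize the sequence $(g_j)$. For $0\leq i\leq j\leq J$ we set
\[
\bar g_j=\sum_{l=0}^J2^{-|l-j|/4}g_l,\qquad U_{i,j}=\sum_{l=i}^j\bar g_l,\qquad V=\max_{0\leq n\leq J}\sum_{j=n}^{2n\wedge J}g_j<\infty.
\]
Our task is to bound $V$. For all $i,j,n\in\{0,\dots,J\}$ we have
\begin{equation}\label{eq:slow}
\bar g_i\leq2^{|i-j|/4}\bar g_j\qquad\text{and}\qquad U_{\lceil n/2\rceil,\,2n\wedge J}\leq CV.
\end{equation}
The second bound holds because $\sum_{j\in I}\bar g_j\leq C\sum_{j\in I}g_j+C\max_lg_l$ for every interval $I$.

A \emph{block of level $p$}, for $0\leq p\leq J$, is a translate $D$ of $\{0,\dots,2^p-1\}^4$. We write $u_D$ for the average of a function $u$ over $D$. The fluctuations of the block averages of $h$ are controlled by the sums $U_{i,j}$.

\begin{lemma}\label{lem:blocks}
If $D\subset D'$ are blocks of levels $p\leq p'$, then
\[
\E(h_D-h_{D'})^2\leq CU_{p,p'}\qquad\text{and}\qquad\E h_D^2\leq CU_{p,J}.
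\]
\end{lemma}

\begin{proof}
Split the frequencies into the shells $\mathcal A_j=\{\pi2^{-j}<|k|\leq2\pi2^{-j}\}$, $j<J$, and the ball $\mathcal A_J=\{|k|\leq2\pi2^{-J}\}$. The symbol of $A$ is at least $c4^{-j}$ on $\mathcal A_j$. Since $h=Gf$, we obtain for every $\rho\in\R^\T$
\begin{equation}\label{eq:shells}
\E\sca{h,\rho}^2\leq C\sum_{j=0}^Jg_j\max_{k\in\mathcal A_j}|\hat\rho(k)|^2.
\end{equation}
The uniform probability $\rho_D$ on $D$ satisfies $|\hat\rho_D(k)|\leq\min(1,C/(2^p|k|))$, and $|\hat\rho_D(k)-\hat\rho_{D'}(k)|\leq C2^{p'}|k|$. The maximum in \eqref{eq:shells} is thus at most $C\min(4^{j-p},1)$ for $\rho=\rho_D$, and at most $C\min(4^{j-p},1,4^{p'-j})$ for $\rho=\rho_D-\rho_{D'}$. Both bounds follow.
\end{proof}

\section{Response to a local shift of the phases}\label{sec:response}

In this section we fix $0\leq j\leq J-5$, set $r=2^j$, and shift the phases by a function that varies at scale $r$. By Lemma~\ref{lem:basic}, block averages then evolve as non-decreasing processes minus a linear drift. As for the velocity increments in Burgers turbulence (see \cite{BBM} for this analogy), their mean square change is at most linear in the size of a small shift. We need to know that the proportionality constant only involves scales near the ones under consideration. To this end, we set
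\[
\sigma_p=\min(1,4^{j-p}),\qquad
\gamma_p=\begin{cases}\sqrt{U_{p,j}}&\text{if }p\leq j,\\ \sqrt{\bar g_p}&\text{if }p\geq j.\end{cases}
\]

\begin{lemma}\label{lem:monotone}
Let $a\in\R^\T$ be non-negative, with $\|a\|_\infty\leq r^{-2}$ and $\|a\|_1\leq r^2$, and let $s=Ga$. There is an absolute constant $\Xi$ such that, for every block $D$ of level $p$ and all $\lambda>0$,
\begin{equation}\label{eq:monotone}
\E\big(h_D(\theta+\lambda s)-h_D(\theta)\big)^2\leq\Xi\,\lambda\sigma_p(\lambda\sigma_p+\gamma_p).
\end{equation}
\end{lemma}

\begin{proof}
Denote the left-hand side by $R_D(\lambda)$, and let $T=\gamma_p/\sigma_p$. Applying \eqref{eq:green} to $a$ at scale $r$, and to $\rho_D$ at scale $2^p$, we see that $0\leq s_D=\sca{a,G\rho_D}\leq C\sigma_p$.

We first show that large shifts control small ones. Assume that for some $b>0$,
\begin{equation}\label{eq:large}
R_D(\lambda)\leq b(\lambda\sigma_p)^2\quad\text{for all }\lambda\geq T.
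\end{equation}
The process $u(\lambda)=h_D(\theta+\lambda s)-h_D(\theta)+\lambda s_D$ starts from $0$, is non-decreasing by Lemma~\ref{lem:basic}, and has stationary increments. Hence $\E u(\lambda)^2=R_D(\lambda)+\lambda^2s_D^2$ is non-decreasing and superadditive in $\lambda$. For $\lambda\leq T$, this yields
\[
R_D(\lambda)\leq\E u(\lambda)^2\leq\frac{\E u(T)^2}{\lfloor T/\lambda\rfloor}\leq\frac{2\lambda}T(b+C)\gamma_p^2=2(b+C)\lambda\sigma_p\gamma_p.
\]
So \eqref{eq:large} implies \eqref{eq:monotone} for $D$, with $2b+C_1$ in place of $\Xi$.

We now argue by downward induction on $p$. If $p>J-5$, then $p>j$, and Lemma~\ref{lem:blocks} and \eqref{eq:slow} give $R_D(\lambda)\leq4\E h_D^2\leq C_2\gamma_p^2$. Thus \eqref{eq:large} holds with $b=C_2$.

If $p\leq J-5$, let $D'\supset D$ be a block of level $p'=\max(p,j)+5\leq J$. We have $\sigma_{p'}=4^{-5}\sigma_p$ and, by \eqref{eq:slow}, $\gamma_{p'}\leq2\gamma_p$ and $U_{p,p'}\leq C\gamma_p^2$. Increasing $C_2$ if needed, Lemma~\ref{lem:blocks} and the induction hypothesis give
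\[
R_D(\lambda)\leq8\,\E(h_D-h_{D'})^2+2R_{D'}(\lambda)\leq C_2\gamma_p^2+2\cdot4^{-5}\,\Xi\,\lambda\sigma_p(\lambda\sigma_p+2\gamma_p).
\]
Thus \eqref{eq:large} holds with $b=C_2+6\cdot4^{-5}\Xi$. In both cases $2b+C_1\leq\Xi$ for the choice $\Xi=4C_2+2C_1$, and the induction is complete.
\end{proof}

After subtracting a local average, we can treat shifts of any sign and any size. Let $\Lambda=\{-8r,\dots,8r-1\}^4$, which is a block of level $j+4$.

\begin{lemma}\label{lem:response}
Let $t\in\R^\T$ satisfy $\|At\|_\infty\leq r^{-2}$ and $\|At\|_1\leq r^2$. Let either $Y=h_D-h_\Lambda$, where $D\subset\Lambda$ is a block of level $p\leq j$, or $Y=m^2r^2h_\Lambda$ and $p=j$. Then, for all $\lambda>0$,
\[
\E Y^2\leq CU_{p,j}\qquad\text{and}\qquad\E\big(Y(\theta+\lambda t)-Y(\theta)\big)^2\leq C\lambda\sqrt{U_{p,j}}.
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:blocks} and \eqref{eq:slow}. For the second choice of $Y$, we use that $m^4r^4U_{j+4,J}\leq C16^{j-J}2^{(J-j)/4}\bar g_j\leq C\bar g_j$.

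If $\lambda\geq\gamma_p$, the second bound follows from the first, as $4\E Y^2\leq C\gamma_p^2\leq C\lambda\gamma_p$. Suppose that $\lambda\leq\gamma_p$. Write $t=s_+-s_-$, where $s_\pm=G(At)_\pm$ and $(At)_\pm$ are the positive and negative parts of $At$. The increment to be estimated has the same law as $Y(\theta+\lambda s_+)-Y(\theta+\lambda s_-)$. We apply Lemma~\ref{lem:monotone} to $s_+$ and $s_-$ and to the blocks $D$ and $\Lambda$. Since $mr\leq1$ and $\gamma_{j+4}\leq2\gamma_p$, each of the resulting terms is at most $C\lambda(\lambda+\gamma_p)\leq C\lambda\gamma_p$.
\end{proof}

\section{Charges in random cubes}\label{sec:charges}

We now turn Lemma~\ref{lem:response} into information on $\nu$. A smooth average of a charge configuration need not be an integer, so we represent it as the mean of the total charge in a random cube. Writing an energy in terms of the charges of simple sets is in the spirit of Fefferman and de la Llave \cite{FL}. The random rotation of the cube is a familiar device in discrepancy theory \cite{Beck}.

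\subsection{Cost of a visible charge}

Let $Q=[-\frac12,\frac12)^4$, let $0\leq j\leq J-5$ and $r=2^j$. Let $O$ be a uniform rotation of $\R^4$, and let $\xi$ be the sum of two independent uniform points of $rQ$, independent of $O$. We write $\Ec$ for the expectation over $(\xi,O)$. The random cube
\[
B_j=\xi+rOQ
\]
is contained in the ball of radius $3r$ around the origin. For $0\leq l\leq j$, let $\cP_{l,j}$ be its partition into $16^{j-l}$ cubes of side $2^l$. For a function $q$ on $\Z^4$ and $B\subset\R^4$, put $q(B)=\sum_{x\in B\cap\Z^4}q_x$. We define, for $i\leq j$,
\[
X_j(q)=\Ec\,q(B_j),\qquad e_{l,j}(q)=\Ec\sum_{B\in\cP_{l,j}}q(B)^2,\qquad\cE_{i,j}(q)=\sum_{l=i}^je_{l,j}(q).
\]
Since $|n|\leq n^2$ for every integer $n$, we have
\begin{equation}\label{eq:integer}
|X_j(q)|\leq e_{l,j}(q)\qquad\text{for all }q\in\Z^\T\text{ and }l\leq j.
\end{equation}

Observe that $X_j(q)=\sca{q,t_j}$, where $t_j(x)$ is the probability that $x\in B_j$. As $L\geq32r$, we can view $t_j$ as a function on $\T$. The second differences of the density of $\xi$ along the axes have $L^1$ norm at most $4r^{-2}$. Therefore $|\Delta t_j|\leq16r^{-2}$, and
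\begin{equation}\label{eq:tj}
\|At_j\|_\infty\leq Cr^{-2},\qquad\|At_j\|_1\leq Cr^2.
\end{equation}
Moreover $\xi$ is uniform modulo $\Z^4$, so that $\sum_xt_j(x)=r^4$. As $t_j\geq0$, it follows that $|\hat t_j(k)|\geq r^4/2$ for $|k|\leq1/(3r)$, and in particular for $|k|\leq2\pi2^{-j-5}$. By \eqref{eq:g} and \eqref{eq:parseval},
\begin{equation}\label{eq:gX}
g_{j+5}\leq C\,16^{-j}\,\E\sca{f,t_j}^2=C\,16^{-j}\int X_j^2\,\dd\nu.
\end{equation}

The next lemma bounds $\cE_{i,j}(Av)$ in terms of block averages of $v$. The point is that no factor proportional to the number $j-i+1$ of scales appears. Its proof, which is a Fourier computation, is given in the appendix. For $p\leq j$, let $\Pi_p$ be the operator that averages over the blocks of level $p$ partitioning $\Lambda=\{-8r,\dots,8r-1\}^4$.

\begin{lemma}\label{lem:fourier}
For all $v\in\R^\T$ and $0\leq i\leq j$,
\[
\cE_{i,j}(Av)^{1/2}\leq C\sum_{p=0}^i2^{(p-i)/2}\big\|\Pi_p(v-v_\Lambda)\big\|_{\ell^2(\Lambda)}+Cm^2r^4|v_\Lambda|.
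\]
\end{lemma}

Together with the results of the previous section, it gives the following two estimates.

\begin{proposition}\label{prop:cost}
For all $0\leq i\leq j\leq J-5$ and $K>0$,
\begin{equation}\label{eq:cost}
\int e_{j,j}\,\dd\nu\leq C\,16^j\,\bar g_j\qquad\text{and}\qquad
\int_{\{|X_j|\geq K\}}\cE_{i,j}\,\dd\nu\leq C\,16^j\,\frac{\sqrt{U_{i,j}}}K.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:slow}, we have $U_{p,j}\leq C2^{(i-p)/4}U_{i,j}$ for $p\leq i$. Note also that $\|\Pi_p(v-v_\Lambda)\|^2_{\ell^2(\Lambda)}$ is $|\Lambda|=16^4r^4$ times the average of $(v_D-v_\Lambda)^2$ over the blocks $D$ of the partition.

Apply Lemma~\ref{lem:fourier} to $v=h$ with $i=j$. Minkowski's inequality and the first bound of Lemma~\ref{lem:response} give $\E\,e_{j,j}(f)\leq Cr^4\bar g_j$. By \eqref{eq:parseval}, this is the first estimate.

Next, apply Lemma~\ref{lem:fourier} to $v=h(\theta+\lambda t_j)-h(\theta)$. By \eqref{eq:tj}, the second bound of Lemma~\ref{lem:response} holds for $t_j$, up to a change of constant. Using \eqref{eq:parseval} and Minkowski's inequality again, we find
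\[
4\int\cE_{i,j}\sin^2(\pi\lambda X_j)\,\dd\nu=\E\,\cE_{i,j}(Av)
\leq Cr^4\lambda\Big(\sum_{p=0}^i2^{(p-i)/2}U_{p,j}^{1/4}\Big)^2\leq Cr^4\lambda\sqrt{U_{i,j}}.
\]
We average this inequality over $\lambda\in(0,1/K)$. As $K\int_0^{1/K}\sin^2(\pi\lambda x)\,\dd\lambda\geq\frac12-\frac1{4\pi}$ when $|x|\geq K$, the second estimate follows.
\end{proof}

\subsection{Merging of charges}

With \eqref{eq:integer}, Proposition~\ref{prop:cost} bounds the contribution to $\int X_j^2\dd\nu$ of each dyadic range of values of $|X_j|$. The bound is the same for all ranges, so it cannot be summed. For large charges we gain by distinguishing two cases. Either the charge is already concentrated at smaller scales, and then $\cE_{i,j}$ is quadratic in it. Or it has just been assembled from smaller charges, which cannot happen at many scales.

To quantify the second case, let $M>0$, let $\chi_M(n)=\min(|n|,M)$, and set
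\[
\Phi^M_l=16^{-l}\int\Ec\,\chi_M\big(q(B_l)\big)\,\nu(\dd q),\qquad0\leq l\leq J-5.
\]

\begin{lemma}\label{lem:merge}
For all $l\leq j\leq J-5$,
\begin{equation}\label{eq:partition}
\int\Ec\sum_{B\in\cP_{l,j}}\chi_M\big(q(B)\big)\,\nu(\dd q)=16^j\,\Phi^M_l.
\end{equation}
The sequence $(\Phi^M_l)$ is non-increasing, and $\Phi^M_l\leq CV/(l+1)$.
\end{lemma}

\begin{proof}
Given $O$, the centre of each cube of $\cP_{l,j}$ is uniform modulo $\Z^4$, and so is the centre of $B_l$. Thus \eqref{eq:partition} follows from the translation invariance of $\nu$. The function $\chi_M$ is subadditive, so the sum in \eqref{eq:partition} is non-increasing in $l$, which proves the monotonicity. Finally, $\chi_M(n)\leq n^2$ for integer $n$, so $\Phi^M_l\leq C\bar g_l$ by Proposition~\ref{prop:cost}. Monotonicity and \eqref{eq:slow} then yield
\[
\frac{l+1}2\,\Phi^M_l\leq\sum_{p=\lceil l/2\rceil}^l\Phi^M_p\leq CU_{\lceil l/2\rceil,l}\leq CV.\qedhere
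\]
\end{proof}

We can now estimate the tail of $X_j$, summed over a range of scales. For $0\leq n\leq J-5$, let $I_n=\{n,\dots,2n\wedge(J-5)\}$ and
\[
T_n(K)=K^2\sum_{j\in I_n}16^{-j}\,\nu\big(|X_j|\geq K\big).
\]

\begin{proposition}\label{prop:tail}
For all $K>0$, we have $T_n(K)\leq CKV$ and $T_n(K)\leq C\sqrt V$. Moreover, for $K\geq2$,
\begin{equation}\label{eq:tail}
T_n(K)\leq CVK^{-1/2}+C\sqrt V\,K^{-1/4}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:integer}, Markov's inequality and Proposition~\ref{prop:cost}, we have $16^{-j}\nu(|X_j|\geq K)\leq C\bar g_j/K$. Summing over $j\in I_n$ and using \eqref{eq:slow} gives the first bound.

For the second one, take $j\in I_n$ and $i=j-\lfloor n/2\rfloor\geq\lceil n/2\rceil$. Then $U_{i,j}\leq CV$, while $\cE_{i,j}\geq\frac{n+1}2|X_j|$ by \eqref{eq:integer}. Proposition~\ref{prop:cost} gives
\[
16^{-j}\,\nu\big(|X_j|\geq K\big)\leq\frac{C\sqrt V}{(n+1)K^2},
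\]
and $I_n$ has at most $n+1$ elements.

We turn to \eqref{eq:tail}. Let $K\geq2$, $M=K/2$ and $\tau=\lfloor nK^{-3/2}\rfloor$, so that
\begin{equation}\label{eq:tau}
\tau\leq\lfloor n/2\rfloor\qquad\text{and}\qquad\tau+1\geq\tfrac12(n+1)K^{-3/2}.
\end{equation}
For $j\in I_n$, put $i=j-\tau$ and
\[
d_j(q)=\Ec\Big(\sum_{B\in\cP_{i,j}}\chi_M\big(q(B)\big)-\chi_M\big(q(B_j)\big)\Big)\geq0.
\]
By \eqref{eq:partition}, $\int d_j\,\dd\nu=16^j(\Phi^M_{j-\tau}-\Phi^M_j)$. Let $i\leq l\leq j$. Using the inequality $|x|\leq\chi_M(x)+x^2/M$, then the subadditivity of $\chi_M$ and the bound $\chi_M\leq M$, we obtain
\[
|X_j(q)|\leq\Ec\sum_{B\in\cP_{l,j}}\chi_M\big(q(B)\big)+\frac{e_{l,j}(q)}M\leq M+d_j(q)+\frac{e_{l,j}(q)}M.
\]
Averaging over $l$ shows that
\[
\frac K2\leq d_j+\frac{2\,\cE_{j-\tau,j}}{K(\tau+1)}\qquad\text{on }\{|X_j|\geq K\}.
\]
We integrate over this set and apply Proposition~\ref{prop:cost}. This gives
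\begin{equation}\label{eq:twoterms}
T_n(K)\leq2K\sum_{j\in I_n}\big(\Phi^M_{j-\tau}-\Phi^M_j\big)+\frac C{K(\tau+1)}\sum_{j\in I_n}\sqrt{U_{j-\tau,j}}.
\end{equation}
The first sum telescopes. By Lemma~\ref{lem:merge} and \eqref{eq:tau}, it is at most
\[
\tau\,\Phi^M_{n-\tau}\leq\frac{C\tau V}{n+1}\leq CVK^{-3/2}.
\]
Next, $\sum_{j\in I_n}U_{j-\tau,j}\leq C(\tau+1)V$ by \eqref{eq:slow}. By the Cauchy--Schwarz inequality and \eqref{eq:tau}, the second term of \eqref{eq:twoterms} is then at most
\[
\frac CK\sqrt{\frac{(n+1)V}{\tau+1}}\leq C\sqrt V\,K^{-1/4}.
\]
This proves \eqref{eq:tail}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

It remains to integrate Proposition~\ref{prop:tail} over $K$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start with (ii) for $\beta<\infty$. Recall that $g_j\leq C$ for $j\leq4$, so we may assume that $J\geq5$. Let $R\geq2$ and $0\leq n\leq J-5$. We use the three bounds of Proposition~\ref{prop:tail} on $(0,1/R)$, $[1/R,R]$ and $(R,\infty)$ respectively. With \eqref{eq:gX}, we get
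\[
\sum_{j\in I_n}g_{j+5}\leq C\sum_{j\in I_n}16^{-j}\int X_j^2\,\dd\nu=2C\int_0^\infty T_n(K)\frac{\dd K}K\leq C\Big(\frac V{\sqrt R}+\sqrt V\log R\Big).
\]
Each interval $\{n',\dots,2n'\wedge J\}$ is covered by $\{0,\dots,4\}$ and at most three intervals of the form $5+I_n$. Hence
\[
V\leq C+\frac{CV}{\sqrt R}+C\sqrt V\log R.
\]
We fix $R$ so that the second term on the right is at most $V/2$. As $V$ is finite, we conclude that $V\leq C$, which is (ii).

We now deduce (i). Covering $\{0,\dots,n\}$ by intervals of the form $\{n',\dots,2n'\}$, we see that $\sum_{j\leq n\wedge J}g_j\leq C\log(n+2)$ for all $n$. Also, $g_j\leq C$ for all $j$. By \eqref{eq:shells},
\[
\E(h_x-h_0)^2\leq C\sum_{j=0}^Jg_j\min(1,4^{-j}|x|^2)\leq C\log\log(|x|+3),\qquad
\E h_0^2\leq C\sum_{j=0}^Jg_j\leq C\log\log(3/m).
\]
By Lemma~\ref{lem:basic}, the variances of $\phi_0$ and $\phi_x-\phi_0$ under $\mu_\beta$ have expectation at most $4G(0,0)/\beta\leq C/\beta$. This gives (i).

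Finally, let $\beta=\infty$ and fix $W$. In the variable $\psi=\phi+\theta$, we see that $\theta\mapsto\min H-\frac12\sca{\theta,A\theta}$ is a minimum of affine functions. It is therefore concave, and $\min H$ is differentiable at almost every $\theta$. At such a point every minimizer $\phi$ satisfies $A\phi=-\nabla\min H$, so the minimizer is unique. As $H$ is continuous and differs from a positive definite quadratic form by a bounded function, $\mu_\beta$ then converges to $\mu_\infty$ as $\beta\to\infty$, together with its moments. Both (i) and (ii) pass to the limit by Fatou's lemma.
\end{proof}

\section{Open questions and future work}\label{sec:open}

Theorem~\ref{thm:main} gives the predicted order of growth as an upper bound only. A matching lower bound cannot be uniform in the disorder, since $W$ may vanish. One would like to prove it for every non-constant potential, and to obtain the amplitude $\frac1{18}$ in \eqref{eq:prediction} when the minimal period is $1$. In our notation, the expected mechanism is that opposite charges cancel in pairs, so that $\Phi^M_l-\Phi^M_{l+1}$ is of order $(\Phi^M_l)^2$. This is only a heuristic: we have proved no such factorization property for $\nu$.

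The same double logarithm is predicted in situations that can be realized physically. Examples are planar charge density waves with Coulomb interactions \cite{CGL} and three-dimensional XY systems pinned on a surface \cite{FV,RZ}. In both cases the symbol of the effective elastic operator is of order $|k|$ in dimension two. Its square is then of order $|k|^d$, which is the property behind Lemma~\ref{lem:fourier}. We expect that the method applies, but the localization step in that lemma uses that $A$ has finite range. It would also be useful to replace the mass by Dirichlet boundary conditions, as in \cite{DEHP}.

Fields with several components, such as vortex lattices, are more delicate. The spectral measure can be defined in the same way, but Theorem~\ref{thm:fkg} no longer applies, and we know of no substitute for Lemma~\ref{lem:monotone}.

\appendix

\section{Proof of Lemma~\ref{lem:fourier}}

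\begin{proof}
The map $q\mapsto\cE_{i,j}(q)^{1/2}$ is a seminorm, and it depends only on the values of $q$ in the ball of radius $3r$. Let $w=(v-v_\Lambda)\mathbf 1_\Lambda$, seen as a finitely supported function on $\Z^4$. In that ball, $Av=Aw+m^2v_\Lambda$. A cube of side $2^l$ contains at most $C16^l$ lattice points, so the constant function $1$ satisfies $\cE_{i,j}(1)\leq C\sum_{l\leq j}16^{j-l}16^{2l}\leq Cr^8$. This accounts for the last term in the lemma, and it remains to bound $\cE_{i,j}(Aw)$.

We start from the average decay of the Fourier transform of a cube,
\begin{equation}\label{eq:average}
\Ec\,\big|\widehat{\mathbf 1_Q}(O^{-1}k)\big|^2\leq C(1+|k|)^{-5},\qquad k\in\R^4.
\end{equation}
This is a special case of \cite{BHI}, and can be checked directly. We have $\widehat{\mathbf 1_Q}(y)=\prod_{a=1}^4\frac{\sin(y_a/2)}{y_a/2}$. On the sphere of radius $R\geq1$, one coordinate, say $y_1$, satisfies $|y_1|\geq R/2$, and the square of the corresponding factor is at most $16R^{-2}$. On each of the two caps where this holds, the uniform measure is at most $CR^{-3}\dd y_2\dd y_3\dd y_4$. The other three factors are square integrable, which proves \eqref{eq:average}.

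Let $u$ be finitely supported on $\Z^4$. Given $O$, the centre of each of the $16^{j-l}$ cubes of $\cP_{l,j}$ has a density bounded by $16^{-j}$. By Plancherel's formula and \eqref{eq:average},
\[
e_{l,j}(u)\leq16^{-l}\,\Ec\int_{\R^4}u(z+2^lOQ)^2\,\dd z\leq C\int_{\R^4}|\hat u(k)|^2\frac{16^l\,\dd k}{(1+2^l|k|)^5}\leq C\int_{[-\pi,\pi]^4}|\hat u(k)|^2\frac{16^l\,\dd k}{(1+2^l|k|)^5}.
\]
In the last step we used that $\hat u$ is periodic and that, for $k\in[-\pi,\pi]^4$,
\[
\sum_{n\in\Z^4\setminus\{0\}}(1+2^l|k+2\pi n|)^{-5}\leq C2^{-5l}\leq C(1+2^l|k|)^{-5}.
\]
We take $u=Aw$, for which $|\hat u|^2\leq C(|k|^4+16^{-j})|\hat w|^2$. Since
\[
\sum_{l=i}^j\frac{(2^l|k|)^4+16^{l-j}}{(1+2^l|k|)^5}\leq\frac C{1+2^i|k|},
\]
we arrive at
\[
\cE_{i,j}(Aw)\leq C\|w\|_*^2,\qquad\text{where }\ \|w\|_*^2:=\int_{[-\pi,\pi]^4}\frac{|\hat w(k)|^2}{1+2^i|k|}\,\dd k.
\]

Now write $w=\Pi_iw+\sum_{p<i}w_p$, with $w_p=(\Pi_p-\Pi_{p+1})w$, all functions being extended by zero outside $\Lambda$. We have $\|\Pi_iw\|_*\leq C\|\Pi_iw\|_2$ and $\|w_p\|_2\leq\|\Pi_pw\|_2$. The function $w_p$ has zero sum on each block of level $p+1$ of the partition. By the Poincar\'e inequality in these blocks, $|\sca{w_p,\eta}|\leq C2^p\|w_p\|_2\|\nabla\eta\|_2$ for all $\eta\in\ell^2(\Z^4)$. Choosing $\hat\eta=\hat w_p/(|k|^2+\varepsilon)$ on $[-\pi,\pi]^4$ and letting $\varepsilon\to0$, we get
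\[
\int_{[-\pi,\pi]^4}\frac{|\hat w_p(k)|^2}{|k|^2}\,\dd k\leq C4^p\|w_p\|_2^2.
\]
By the Cauchy--Schwarz inequality,
\[
\|w_p\|_*^2\leq2^{-i}\int_{[-\pi,\pi]^4}\frac{|\hat w_p(k)|^2}{|k|}\,\dd k\leq C2^{p-i}\|\Pi_pw\|_2^2.
\]
The triangle inequality for $\|\cdot\|_*$ concludes the proof.
\end{proof}

\end{document}
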